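\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\hm}{\widehat\mu}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\epsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title[Dimension for semialgebraic and non-compact systems]
{The Eckmann--Ruelle conjecture for semialgebraic and non-compact
random dynamical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

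\begin{document}

\begin{abstract}
We prove that every hyperbolic ergodic measure of a semialgebraic map,
deterministic or random, is exact dimensional and satisfies a formula of
Ledrappier--Young type. The map may be discontinuous and non-invertible, the
phase space may be non-compact, and the Lyapunov exponents may be infinite.
No integrability is assumed near the singular set or at infinity. In
particular, the adaptedness condition of Katok and Strelcyn can be removed from
the dimension theory of rational maps and algebraic billiards. The proof cuts
the $n$-th iterate into exponentially many almost affine pieces and replaces
unstable manifolds by measurable partitions. The same conclusions follow for
piecewise $C^2$ systems with log-integrable norms on an arbitrary Riemannian
manifold, with no condition on the geometry or on the boundaries of the pieces.
\end{abstract}
\maketitle
\tableofcontents

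\section{Introduction}

Entropy, Lyapunov exponents and dimension are tied together by the central
theorems of smooth ergodic theory. Let $\mu$ be an ergodic measure of a $C^2$
diffeomorphism of a compact manifold, with exponents $\lambda_j$ of
multiplicities $m_j$. Ledrappier and Young \cite{LY} refined the
Margulis--Ruelle inequality \cite{Ru} and Young's formula for surfaces \cite{Y}
to the identity
\[
 h_\mu=\sum_{\lambda_j>0}\lambda_j\gamma_j=\sum_{\lambda_j<0}|\lambda_j|\gamma_j,
 \qquad 0\leq\gamma_j\leq m_j .
\]
Barreira, Pesin and Schmeling \cite{BPS} then proved the conjecture of Eckmann
and Ruelle \cite{ER}: if no exponent vanishes, then $\log\mu(B(x,r))/\log r$
converges almost everywhere to $\sum_j\gamma_j$ as $r\to0$.

Many natural systems have singularities or act on non-compact spaces. Since the
work of Katok and Strelcyn \cite{KS}, the standard way to treat a singular set
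$\mathcal S$ has been to restrict attention to \emph{adapted} measures, that is,
to assume
\begin{equation}\label{adapted}
 \int|\log d(x,\mathcal S)|\,\mathrm d\mu(x)<\infty .
\end{equation}
This is a standing hypothesis for billiards and for meromorphic maps
\cite{CDLZ,DV}. On non-compact manifolds one imposes its analogue at infinity
\cite{BRW,LQ}. Most recently, Lian and Zhang \cite{LZ} obtained the
Margulis--Ruelle inequality for $C^2$ random systems on complete manifolds,
assuming that the first two derivatives and a regular radius of the manifold
are log-integrable.

Such hypotheses are real restrictions. Non-adapted measures of positive entropy
exist for dispersing billiards \cite{CDLZ}. Without \eqref{adapted}, Pesin's
invariant manifolds may disappear: a map $x\mapsto ax+b\bmod 1$ with $0<a<1$ and
irrational rotation number \cite{LN} has a negative exponent, but its typical
points have no stable neighborhood. On non-compact manifolds, even the
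Margulis--Ruelle inequality can fail for smooth maps \cite{Ri}.

In this paper we show that none of these hypotheses is needed when the map is
given by algebraic formulas. For such a map, the relations between entropy,
exponents and dimension hold for \emph{every} ergodic measure whose exponents
exist; see Theorem \ref{main}. The same method applies to piecewise smooth
systems. There it removes the geometric hypothesis of \cite{LZ} and replaces
their inequality by the dimension formula; see Theorem \ref{smooth}.

We mention the closest earlier results. Dimension formulas are known for
piecewise monotone interval maps \cite{HR}, for classes of hyperbolic maps with
singularities \cite{ST}, for non-degenerate endomorphisms \cite{Sh}, for random
diffeomorphisms of compact manifolds \cite{LX}, and for $C^1$ diffeomorphisms
under domination \cite{To}. For stationary measures, see \cite{Fe,BR,BL}.
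Bru\'e, Colombo and Johansson \cite{BCJ} proved Pesin's formula without invariant
manifolds, for measures comparable to volume and maps with integrable regularity
bounds. To our knowledge, exact dimensionality for general non-adapted measures
was not known even for birational maps of the plane.

The proof has a geometric part and an entropy part. The graph of the $n$-th
iterate of a semialgebraic map has exponential complexity. A quantitative form of
Kurdyka's decomposition \cite{Ku} cuts it into $e^{O(n)}$ pieces which are flat up
to an exponentially small angle, at all scales and however close they come to the
singularities. For a first return map these pieces form a partition of finite
entropy, by the observation used by Ma\~n\'e in \cite{Ma}. We then show that such
a partition is all that the dimension theory needs. The scheme of partial
entropies comes from \cite{LY}, and the use of measurable partitions in place of
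open pieces of leaves is in the spirit of \cite{Fe}.

\subsection{Dimension formula for semialgebraic systems}
Throughout, $M$ is a Riemannian manifold of dimension $d$, not necessarily compact
or complete, and $\theta$ is an invertible measure-preserving map of a Polish
probability space $(\Omega,\mathbb P)$. A \emph{random dynamical system} (RDS) is a
measurable family of maps $\varphi_\omega:M\to M$. We write
\[
 \varphi^n_\omega=\varphi_{\theta^{n-1}\omega}\circ\dots\circ\varphi_\omega,
 \qquad \varPhi(\omega,x)=(\theta\omega,\varphi_\omega x).
\]
The pair $(\varphi,\mu)$ is an \emph{ergodic RDS} if $\mu$ is a $\varPhi$-invariant
ergodic probability measure with marginal $\mathbb P$. Its sample measures are
denoted by $\mu_\omega$, and $h=h_\mu(\varphi)$ is the entropy of $\varPhi$ relative
to $\theta$. A single map corresponds to a one-point space $\Omega$.

Let $(X,\hm,T)$ be the natural extension of $(\varPhi,\mu)$. A point $z\in X$ is a
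two-sided orbit, and $(\omega(z),x(z))$ is its position at time zero. We denote by
$\hm_\omega$ the conditional measures over $\Omega$, and by $D^n(z)=D^n(\omega,x)$
the derivative of $\varphi^n_\omega$ at $x$.

\begin{definition}[Semialgebraic RDS]
The RDS $(\varphi,\mu)$ is \emph{semialgebraic} if the following hold.
\begin{itemize}
\item $M$ is a smooth semialgebraic submanifold of a Euclidean space. Its
Riemannian metric is arbitrary.
\item $\varphi_\omega=f(\mathbf c(\omega),\cdot)$, where $f:P\times M\to M$ is a
semialgebraic map, not necessarily continuous, and $\mathbf c:\Omega\to P$ is
measurable.
\item For $\mu$-a.e. $(\omega,x)$, the map $\varphi_\omega$ is $C^1$ near $x$.
\end{itemize}
\end{definition}

The last condition says only that the singular set has measure zero. The
definition covers polynomial and piecewise polynomial maps of $\R^d$, rational maps
of real or complex projective manifolds, and billiards in bounded semialgebraic
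tables. A partially defined map is extended by a constant.

\begin{definition}[Lyapunov spectrum]\label{spectrum}
Let $+\infty\geq\lambda_1>\dots>\lambda_p\geq-\infty$. We call $\{(\lambda_j,m_j)\}$ a
\emph{Lyapunov spectrum} of $(\varphi,\mu)$ if there are a set $\Gamma\subset X$ of
positive measure and a measurable splitting $T_{x(z)}M=\bigoplus_jE_j(z)$ over
$\Gamma$, with $\dim E_j(z)=m_j$, such that for $z\in\Gamma$:
\begin{itemize}
\item $D^n(z)E_j(z)\subset E_j(T^nz)$ whenever $n\geq1$ and $T^nz\in\Gamma$;
\item along these times, $\frac1n\log|D^n(z)v|\to\lambda_j$ uniformly over unit
vectors $v\in E_j(z)$.
\end{itemize}
We denote by $m^0$ the multiplicity of the exponent $0$, and call $\mu$
\emph{hyperbolic} if $m^0=0$.
\end{definition}

If $\log^+|D^1|$ is integrable, the usual spectrum has these properties. More
generally, by Lemma \ref{exists}, a spectrum with $\lambda_1<\infty$ exists as soon as
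\begin{equation}\label{finite}
 \limsup_{n\to\infty}\tfrac1n\log|D^n(\omega,x)|<\infty\qquad\mu\text{-a.e.}
\end{equation}

Since unstable manifolds may not exist, we identify the numbers $\gamma_j$ through a
local entropy of Brin--Katok type \cite{BK}. Let $\beta$ be a partition of $X$ with
finite entropy and let $s\in\R$. Denote by $\beta^s_n$ the join of $T^{-k}\beta$ over
the integers $k$ between $0$ and $sn$, and put
\begin{equation}\label{local}
 \overline h_\beta(s)=\limsup_{n\to\infty}-\frac1n\log\hm_{\omega(z)}
 \big\{z'\in\beta^s_n(z):\ d(x(z'),x(z))<e^{-n}\big\}.
\end{equation}
This is almost surely constant in $z$ (Lemma \ref{cubes}). Let
$\overline h(s)=\sup_\beta\overline h_\beta(s)$, and define $\underline h_\beta(s)$ and
$\underline h(s)$ with $\liminf$. For the trivial partition we get the upper and lower
pointwise dimensions of the sample measures, denoted by $\overline{\dim}\,\mu$ and
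$\underline{\dim}\,\mu$. In what follows, every sum involving $\gamma_j$ runs only over
indices with $0<|\lambda_j|<\infty$.

\begin{thm}\label{main}
Let $(\varphi,\mu)$ be an ergodic semialgebraic RDS with a Lyapunov spectrum
$\{(\lambda_j,m_j)\}$. Then $h<\infty$, and there are numbers $\gamma_j\in[0,m_j]$ and
$r_+,r_-\geq0$ with the following properties.
\begin{enumerate}
\item[(i)] $\sum_j\gamma_j\leq\underline{\dim}\,\mu\leq\overline{\dim}\,\mu
\leq\sum_j\gamma_j+m^0$. In particular, if $\mu$ is hyperbolic, then
\[
 \lim_{r\to0}\frac{\log\mu_\omega(B(x,r))}{\log r}=\sum_j\gamma_j
 \qquad\text{for $\mu$-a.e. }(\omega,x).
\]
\item[(ii)] We have
\[
 h=r_++\sum_{\lambda_j>0}\lambda_j\gamma_j=r_-+\sum_{\lambda_j<0}|\lambda_j|\gamma_j .
\]
Here $r_+=0$ if $\lambda_1<\infty$, and $r_-=0$ if $\lambda_p>-\infty$ and $\varPhi$ is
invertible mod $0$.
\item[(iii)] If $\mu$ is hyperbolic, then for $\pm s\geq0$,
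\[
 \underline h(s)=\overline h(s)=r_\pm|s|+\sum_j\gamma_j\max\{1,\lambda_js\}.
\]
\end{enumerate}
\end{thm}

By (iii), the slope of the local entropy jumps by $|\lambda_j|\gamma_j$ at
$s=1/\lambda_j$. So each $\gamma_j$ is uniquely determined for a hyperbolic measure.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{main}, the following hold.
\begin{enumerate}
\item[(a)] (Margulis--Ruelle inequality) $h\leq\sum_{\lambda_j>0}m_j\lambda_j$.
\item[(b)] (Pesin's formula) Equality holds if $\lambda_1<\infty$ and the sample measures
are absolutely continuous.
\item[(c)] (Young's formula) If $\varPhi$ is invertible mod $0$, $p=2$ and
$\lambda_1>0>\lambda_2$, then the pointwise dimension equals
$h\,(1/\lambda_1+1/|\lambda_2|)$, where $1/\infty=0$.
\end{enumerate}
\end{corollary}

Parts (a) and (c) are immediate. In (b) the dimension is $d$, so (i) forces
$\gamma_j=m_j$.

\begin{remark}
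Part (c) applies to every hyperbolic ergodic measure of a birational map of a complex
projective surface which satisfies \eqref{finite} and does not charge the indeterminacy
points. It also applies to every ergodic measure, not charging the singular set, of a
planar finite horizon dispersing billiard with smooth algebraic scatterers. There the
stable and unstable lines \cite{CM} and Birkhoff's theorem provide a spectrum, possibly
with infinite exponents.
\end{remark}

\subsection{Non-compact and piecewise smooth systems}
For general smooth maps some control is necessary, by \cite{Ri}. We use the following
condition.

\begin{itemize}
\item[(H)] There are a countable measurable partition $\mathcal A$ of $\Omega\times M$ with
finite entropy, a function $\ell\geq1$ in $L^1(\mu)$, and $C^2$ maps $\varphi_{\omega,a}$
$(a\in\mathcal A)$ from open subsets of $M$ to $M$, with this property. For $\mu$-a.e.
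$(\omega,x)\in a$, the map $\varphi_{\omega,a}$ is defined on $B(x,e^{-\ell(\omega,x)})$,
sends $x$ to $\varphi_\omega x$, and satisfies
\[
 |\mathrm d\varphi_{\omega,a}|\leq e^{\ell(\omega,x)},\qquad
 |\nabla\mathrm d\varphi_{\omega,a}|\leq e^{\ell(\omega,x)}
\]
on that ball. The derivative $D^1(\omega,x):=\mathrm d_x\varphi_{\omega,a}$ is measurable.
\end{itemize}

\begin{thm}\label{smooth}
An ergodic RDS satisfying {\rm(H)} has a Lyapunov spectrum with $\lambda_1<\infty$, and all
conclusions of Theorem \ref{main} and Corollary \ref{cor} hold for it.
\end{thm}

\begin{remark}
Hypothesis (H1) of \cite{LZ} implies (H) with the trivial partition. Their hypothesis (H2)
on the regular radius is therefore unnecessary. The atoms of $\mathcal A$ are arbitrary
measurable sets, so (H) holds for every invariant measure of a piecewise affine map with
finitely many pieces. We make no claim about invariant manifolds, or about absolute
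continuity along them when equality holds in Corollary \ref{cor}(a).
\end{remark}

The rest of the paper is arranged as follows. Section \ref{S2} collects facts on information
functions and states a general criterion, Theorem \ref{criterion}. In Section \ref{S3} we
construct the partitions that replace unstable manifolds. Section \ref{S4} bounds the
information of an orbit segment from above and below, and Section \ref{S5} proves the
criterion. In Section \ref{S6} we deduce Theorems \ref{main} and \ref{smooth}. The
semialgebraic geometry is in Appendix \ref{app}.

\section{Information and local entropies}\label{S2}
In this section we record the pointwise form of the usual entropy inequalities, and isolate
the property shared by our two classes of systems. The dynamical data are taken to be Borel,
and invariant null sets are discarded without comment.

\subsection{Information functions}
Let $\xi$ be a countable partition and $\eta$ a measurable partition of a Lebesgue probability
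space. We write $I(\xi|\eta)(z)$ for minus the logarithm of the conditional measure of $\xi(z)$
given $\eta$, and $H(\xi|\eta)$ for its integral. The chain rule reads
\[
 I(\xi\vee\xi'|\eta)=I(\xi|\eta)+I(\xi'|\eta\vee\xi).
\]
For sequences of functions, $u_n\lesssim u_n'$ means that $u_n\leq u_n'+o(n)$ almost surely.
The next lemma is a standard device of information theory; compare \cite{AC}.

\begin{lemma}\label{calc}
Let $\xi_n$ be countable partitions and $\eta_n$ measurable partitions.
\begin{enumerate}
\item[(a)] If $q_n(\cdot|z)$ is a probability vector on $\xi_n$ depending measurably on
$\eta_n(z)$, then $I(\xi_n|\eta_n)(z)\lesssim-\log q_n(\xi_n(z)|z)$.
\item[(b)] If $\eta_n'$ refines $\eta_n$, then $I(\xi_n|\eta_n')\lesssim I(\xi_n|\eta_n)$.
\item[(c)] $I(\xi_n|\eta_n)(z)\lesssim\log\#\{\text{atoms of $\xi_n$ meeting }\eta_n(z)\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $q_n(\xi_n(z)|z)e^{I(\xi_n|\eta_n)(z)}$ has integral at most $1$. By Markov's
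inequality and the Borel--Cantelli lemma, it is eventually at most $n^2$. This proves (a).
For (b), apply (a) to $\eta_n'$, with $q_n$ the conditional law of $\xi_n$ given $\eta_n$.
For (c), let $q_n$ be uniform on the atoms of positive conditional measure whenever there are
finitely many.
\end{proof}

\subsection{Exponentially affine systems}
Here $D^n$ is any measurable linear cocycle on $TM$ over $\varPhi$.

\begin{definition}\label{affine}
An ergodic RDS is \emph{exponentially affine} if the following hold.
\begin{itemize}
\item[(A0)] Up to a null set, $\Omega\times M$ is a countable union of measurable sets on whose
fibers the maps $\varphi_\omega$ are Lipschitz.
\item[(A1)] Up to a null set, $\Omega\times M$ is a countable union of measurable sets $Y$, each
lying over a compact subset of a chart, with this property. For every $K>0$ there is $C>0$ such
that, for all $n\geq1$, the set $Y\cap\varPhi^{-n}Y$ has a measurable partition into at most
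$e^{Cn}$ pieces, and
\begin{equation}\label{flat}
 \operatorname{dist}\big((v,v'),\operatorname{graph}D^n(\omega,x)\big)\leq e^{-Kn}|(v,v')|
\end{equation}
whenever $(\omega,x)$ and $(\omega,x')$ lie in the same piece. Here $v=x-x'$ and
$v'=\varphi^n_\omega x-\varphi^n_\omega x'$ are computed in the chart.
\end{itemize}
\end{definition}

\begin{thm}\label{criterion}
Let $(\varphi,\mu)$ be exponentially affine and have a Lyapunov spectrum. Assume that
$\lambda_1<\infty$ or $h<\infty$. Then the conclusions of Theorem \ref{main} hold.
\end{thm}

Until the end of Section \ref{S5} we work under these hypotheses. If $\hm$ has an atom, it is
carried by a periodic orbit and the theorem holds with $\gamma_j=r_\pm=0$. So we assume that
$\hm$ has no atoms.

\subsection{Local entropies}
Let $\cE$ be the partition of $X$ according to $\omega(z)$. Then
$h=\sup_\beta h(T,\beta|\cE)$, where $\beta$ runs over the finite partitions of $X$.

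Suppose that $A\subset X$ lies over a compact subset of a chart. Take a cubical grid of mesh
$ce^{-n}$ in the chart, with $c$ so small that the cubes near this compact set have diameter
less than $e^{-n}$. Let $\cD_n$ be the partition which consists of $X\setminus A$ and the sets
$\{z\in A:x(z)\in Q\}$, for $Q$ in the grid.

\begin{lemma}\label{cubes}
Almost everywhere on $A$, minus the logarithm of the measure in \eqref{local} equals
$I(\beta^s_n\vee\cD_n|\cE)+o(n)$. Moreover, $\overline h_\beta(s)$ and $\underline h_\beta(s)$
are almost surely constant on $X$.
\end{lemma}
\begin{proof}
Define $\cD_n'$ like $\cD_n$, with $A$ replaced by the set of all $z$ lying over a compact
neighborhood of $x(A)$. For $z\in A$, let $b_n(z)$ be the $\hm_\omega$-measure of the atom
$(\beta^s_n\vee\cD_n')(z)$, and let $b_n^*(z)$ be the measure in \eqref{local}. Then
$b_n\leq b_n^*$. For large $n$, the set in \eqref{local} is covered by the atoms in
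$\beta_n^s(z)$ that lie over a bounded number of neighboring cubes. Summing over atoms shows
that $\int_Ab_n^*/b_n\,\mathrm d\hm$ is bounded in $n$. Hence $\log(b_n^*/b_n)=o(n)$ almost
everywhere on $A$. Adding the partition $\{A,X\setminus A\}$ changes the information by $o(n)$,
by Lemma \ref{calc}(c). This gives the first statement.

By (A0), we can cover $X$ mod $0$ by countably many such sets $A$ on which $\beta(Tz)$ is
constant and over whose fibers $\varphi_\omega$ is Lipschitz. For $z\in A$, the map $T$ sends
$(\beta^s_n\vee\cD_n\vee\cE)(z)$ into the set in \eqref{local} for the point $Tz$, with $n$
replaced by $n-n_0$ for some $n_0=n_0(z)$. Since $T_*\hm_\omega=\hm_{\theta\omega}$, both local
entropies are non-increasing along orbits. They are therefore invariant, hence constant.
\end{proof}

\section{Construction of measurable partitions}\label{S3}
In this section we pass to a first return map on which differences of orbits obey cone
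estimates. We then use the cones to define a flag of increasing partitions.

\subsection{Cone estimates for a return map}
For small $\ep>0$ put
\[
 \lambda_j^-=\min\{\lambda_j-\ep,1/\ep\},\qquad\lambda_j^+=\max\{\lambda_j+\ep,-1/\ep\}.
\]
We take $\ep$ so small that $\lambda_j^\pm=\lambda_j\pm\ep$ for finite $\lambda_j$, that
$\lambda_j^->\lambda_{j+1}^+$, and that $|\lambda_j^\pm|>2\ep$ with the sign of $\lambda_j$
whenever $\lambda_j\neq0$.

Given a splitting $\R^d=E_1\oplus\dots\oplus E_p$, let $|v|$ be the largest Euclidean norm of a
component of $v$. For $0\leq j\leq p$, let $F_j$ be the projection onto the first $j$ summands
and let $G_j=\mathrm{id}-F_j$. We call $v$ \emph{$j$-fast} if $|F_jv|=|v|$ and \emph{$j$-slow} if
$|G_jv|=|v|$. These are closed conditions, and every vector satisfies at least one of them.
Every vector is $p$-fast, and only $0$ is $0$-fast.

\begin{proposition}\label{model}
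Let $\beta$ be a finite partition of $X$. There are a set $A\subset X$ of positive measure lying
over a compact subset of a chart, a splitting of $\R^d$ with $\dim E_j=m_j$, and a partition
$\alpha$ of $A$ with finite entropy, such that the following hold. Let $R$ be the first return
time to $A$ and $S=T^R$.
\begin{enumerate}
\item[(a)] The atom $\alpha(z)$ determines $R(z)$ and $\beta(T^kz)$ for $0\leq k<R(z)$.
\item[(b)] Let $z,z'$ lie in the same atom of $\cE\vee\alpha$, and put $v=x(z)-x(z')$ and
$v'=x(Sz)-x(Sz')$. Then
\begin{align}
 v\text{ is $j$-fast}&\ \Longrightarrow\ |v'|\geq e^{\lambda_j^-R}|v|
 &&(j\geq1,\ \lambda_j>-\infty),\label{D1}\\
 v'\text{ is $j$-slow}&\ \Longrightarrow\ |v'|\leq e^{\lambda_{j+1}^+R}|v|
 &&(j<p,\ \lambda_{j+1}<\infty).\label{D2}
\end{align}
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $Y$ in (A1) such that the set $A_0$ of points of $\Gamma$ lying over $Y$ has positive
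measure. Let $(E_j)$ be a splitting in the essential range of $z\mapsto(E_j(z))$ on $A_0$, and
let $F_j(z),G_j(z)$ be the projections defined by $(E_j(z))$. Put $\delta=1/20$. After shrinking
$A_0$, we have $|F_j(z)-F_j|\leq\delta$ on $A_0$ for all $j$. In particular, all these
projections have norm at most $2$.

By Definition \ref{spectrum} and Egorov's theorem, we can shrink $A_0$ again and find $N_0$ with
the following property. If $z,T^nz\in A_0$ and $n\geq N_0$, then for all $w\in\R^d$,
\begin{equation}\label{lin}
 |D^nG_j(z)w|\leq\delta e^{\lambda_{j+1}^+n}|w|,\qquad
 |D^nF_j(z)w|\geq\delta^{-1}e^{\lambda_j^-n}|F_j(z)w|,
\end{equation}
in the ranges of $j$ stated in \eqref{D2} and \eqref{D1}, respectively. The second inequality
uses the bound on the projections at $T^nz$. Since $T$ is aperiodic, there is a subset
$A\subset A_0$ of positive measure with $R\geq N_0$, however large $N_0$ is.

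Apply (A1) with $K$ exceeding every finite $|\lambda_j^\pm|$ by at least $1$. Let $\alpha(z)$
record $R(z)$, the piece of $Y\cap\varPhi^{-R(z)}Y$ containing $(\omega(z),x(z))$, and the atoms
of $\beta$ listed in (a). There are $e^{O(n)}$ atoms with $R=n$, and $R$ is integrable by Kac's
formula. Hence $\alpha$ has finite entropy.

Let $z,z'$ be as in (b) and $D=D^{R}(z)$. By \eqref{flat}, there is $w$ with
\[
 |v-w|+|v'-Dw|\leq\rho\,(|v|+|v'|),\qquad\rho=O(e^{-KR}).
\]
Put $a=e^{\lambda_j^-R}$ and $b=e^{\lambda_{j+1}^+R}$. If $N_0$ is large, then
$\rho$, $\rho a^{\pm1}$ and $\rho b^{\pm1}$ are at most $\delta$ in the relevant ranges of $j$.
Using $DG_j(z)=G_j(Sz)D$ and \eqref{lin}, we get
\[
 |G_jv'|\leq\delta|v'|+2\rho(|v|+|v'|)+\delta b|w|\leq4\delta\,(b|v|+|v'|).
\]
Similarly, $DF_j(z)=F_j(Sz)D$ gives
\[
 |F_jv|\leq\delta|v|+2\rho(|v|+|v'|)+2\delta a^{-1}|Dw|\leq6\delta\,(a^{-1}|v'|+|v|).
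\]
As $6\delta<1/2$, these inequalities imply \eqref{D2} and \eqref{D1}.
\end{proof}

From now on we work on $A$, with the normalized measure $\hm_A$, for which $S$ is ergodic. Put
$\kappa=1/\hm(A)$. For an interval $J$ of integers, let $\alpha_J=\bigvee_{k\in J}S^{-k}\alpha$.
Define $\tau_k$ by $S^k=T^{\tau_k}$, so that $\tau_k/k\to\kappa$ almost surely. For two points
$z,z'$, write
\[
 v_k=x(S^kz)-x(S^kz').
\]
These vectors are uniformly bounded.

Call an index $j$ \emph{admissible} if $1\leq j\leq p$, or if $j=0$ and $\lambda_1<\infty$. In
Proposition \ref{model}(b), for admissible $j$, if $v$ is $j$-fast then so is $v'$. Indeed, this is
trivial for $j=p$ and follows from \eqref{D2} for $j=0$. For $0<j<p$, if $v$ is $j$-fast and $v'$ is
$j$-slow, then \eqref{D1}, \eqref{D2} and $\lambda_j^->\lambda_{j+1}^+$ force $v=v'=0$.

Iterating, we obtain the following for admissible $j$, $k\geq0$ and
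$z'\in(\cE\vee\alpha_{[0,k)})(z)$.
\begin{itemize}
\item[(F)] If $v_0$ is $j$-fast, then so are $v_1,\dots,v_k$. If moreover $j\geq1$ and
$\lambda_j>-\infty$, then $|v_0|\leq e^{-\lambda_j^-\tau_k}|v_k|$.
\item[(S)] If $v_k$ is not $j$-fast, then none of $v_0,\dots,v_k$ is, and
$|v_k|\leq e^{\lambda_{j+1}^+\tau_k}|v_0|$.
\end{itemize}

\begin{remark}[Time reversal]\label{reverse}
Replace $S$ by $S^{-1}$, $\alpha$ by $S\alpha$, and the exponents by $-\lambda_p>\dots>-\lambda_1$,
and reverse the order of the summands $E_j$. This exchanges \eqref{D1} and \eqref{D2}. Hence every
consequence of Proposition \ref{model}(b) also holds for the reversed system, whether or not
$\varphi_\omega$ is invertible.
\end{remark}

\subsection{Unstable partitions}
For admissible $j$, write $z\sim_jz'$ if $z,z'$ lie in the same atom of
$\cE\vee\alpha_{(-\infty,0)}$ and $v_k$ is $j$-fast for all $k\leq0$.

\begin{lemma}\label{W}
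The relation $\sim_j$ is an equivalence relation, and its classes are separated by countably many
measurable saturated sets. Thus they form a measurable partition $\cW_j$. Moreover,
$S^{-1}\cW_j=\cW_j\vee\alpha$, the partition $\cW_j$ refines $\cW_{j+1}$, and
$\cW_p=\cE\vee\alpha_{(-\infty,0)}$.
\end{lemma}
\begin{proof}
Transitivity is clear for $j=0$ and $j=p$. Let $0<j<p$, and let $z,z'$ lie in the same atom of
$\cE\vee\alpha_{(-\infty,0)}$. If $z\sim_jz'$, then (F) gives $|v_k|=O(e^{\lambda_j^-\tau_k})$ as
$k\to-\infty$. Otherwise some $v_k$ is not $j$-fast, hence non-zero, and (S) gives
$|v_k|\geq ce^{\lambda_{j+1}^+\tau_k}$ as $k\to-\infty$, with $c>0$. The two estimates are
incompatible. So the first one characterizes $\sim_j$, and transitivity follows from the triangle
inequality.

Give $A$ the second countable topology generated by the functions $\omega$, $\alpha\circ S^k$ and
$x\circ S^k$. Every class is closed. Thus, if $z\not\sim_jz'$, some basic open set contains $z'$ and
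misses the class of $z$. Its saturation separates the two classes. The saturation is an analytic
set, and is therefore measurable. The remaining statements follow from (F) and the definitions.
\end{proof}

Define the \emph{partial entropies}
\[
 h_j=\kappa^{-1}H(\alpha|\cW_j)
\]
for admissible $j$, and put $h_0=0$ if $\lambda_1=\infty$. Then $h_0\leq h_1\leq\dots\leq h_p$. By
Lemma \ref{W}, the chain rule and Birkhoff's theorem,
\begin{equation}\label{birk}
 I(\alpha_{[a,b)}|S^{-a}\cW_j)=\sum_{k=a}^{b-1}I(\alpha|\cW_j)\circ S^k=(b-a)\kappa h_j+o(n)
\end{equation}
almost surely, for admissible $j$ and $0\leq a\leq b=O(n)$.

\begin{lemma}\label{ends}
Let $\widetilde\alpha=\alpha\cup\{X\setminus A\}$. Then
\[
 h(T,\beta|\cE)\leq h_p=h(T,\widetilde\alpha|\cE)\leq h,
\]
and $h_0=0$. For the reversed system, $h_p$ has the same value, and $h_0=0$ if $\varPhi$ is invertible
mod $0$.
\end{lemma}
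\begin{proof}
The past of the process $(T,\widetilde\alpha)$ determines whether $z\in A$, because $\alpha$ records
return times. Together with $\cE$, this past induces the partition $\cW_p$ on $A$. Therefore
$h(T,\widetilde\alpha|\cE)=\hm(A)H(\alpha|\cW_p)=h_p$. By Proposition \ref{model}(a), $\beta$ is
measurable with respect to the factor generated by $\widetilde\alpha$. The partition
$S\alpha\cup\{X\setminus A\}$ generates the same factor, and the same computation applies to it and
$T^{-1}$.

Finally, $\omega(z)$ and the points $x(S^kz)$, $k\leq0$, determine $z$. So $\cW_0$, when defined, is the
partition into points. If $\varPhi$ is invertible, then $(\omega(z),x(z))$ already determines $z$, which
gives the last claim.
\end{proof}

\section{Upper and lower bounds of the information}\label{S4}
The aim of this section is to compute how much information an orbit segment carries when its initial
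point is known up to an error $e^{-n}$. All statements also hold for the reversed system.

\subsection{A coding lemma}
We first show that approximate knowledge of the slow coordinates predicts the future as well as $\cW_j$
does.

\begin{lemma}\label{coding}
Let $j$ be admissible, let $0\leq a_n\leq b_n=O(n)$, and let $\eta_n$ be measurable partitions refining
$\cE\vee\alpha_{[0,a_n)}$. Suppose that for almost every $z$ there are numbers $\rho_n(z)\to0$ with this
property: for all $k\in[a_n,b_n)$ and $z'\in(\eta_n\vee\alpha_{[a_n,k)})(z)$, the vector $v_k$ is
$j$-fast or $|v_k|\leq\rho_n(z)$. Then
\[
 I(\alpha_{[a_n,b_n)}|\eta_n)\lesssim(b_n-a_n)\kappa h_j .
\]
\end{lemma}
\begin{proof}
Fix $\delta>0$. By Lemma \ref{W} and martingale convergence, there is a finite partition $\zeta$ into
$\sim_j$-saturated sets with $H(\alpha|\zeta)\leq\kappa h_j+\delta$. By Lusin's theorem, there is a compact
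set $C\subset A$ with $\hm_A(C)>1-\delta$ on which $\omega$, $\zeta$ and all the functions
$\alpha\circ S^k$, $x\circ S^k$ are continuous.

We claim that there is an integer $l$ with the following property. Suppose that $z,z'\in C$ lie in the same
atom of $\cE\vee\alpha_{[-l,0)}$, and that each $v_k$, $-l\leq k\leq0$, is $j$-fast or has norm at most $1/l$.
Then $\zeta(z)=\zeta(z')$. Indeed, a limit of counterexamples as $l\to\infty$ would be a pair in $C$ with
$z\sim_jz'$ and $\zeta(z)\neq\zeta(z')$, which is impossible.

For $k\in[a_n,b_n)$, let $Z_k(z)$ be the atom $Z$ of $\zeta$, of positive measure, which maximizes the
conditional measure of $S^{-k}(Z\cap C)$ given $\eta_n\vee\alpha_{[a_n,k)}$. Ties are broken by a fixed order.
Suppose that $\rho_n(z)\leq1/l$, $k\geq a_n+l$ and $S^kz\in C$. By the claim, applied at time $k$, every point
$z'$ of $(\eta_n\vee\alpha_{[a_n,k)})(z)$ with $S^kz'\in C$ has $\zeta(S^kz')=\zeta(S^kz)$. Hence
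$Z_k(z)=\zeta(S^kz)$ for almost every such $z$.

Now predict that $S^kz$ lies in the atom $B\in\alpha$ with probability
\[
 (1-\delta)\,\hm_A(B|Z_k(z))+\delta\,\hm_A(B).
\]
This depends only on $(\eta_n\vee\alpha_{[a_n,k)})(z)$. The product of these predictions over $k$ is thus a
probability vector on $\alpha_{[a_n,b_n)}$ depending only on $\eta_n(z)$. For large $n$ and $k\geq a_n+l$, the
probability given to the true atom is at least $e^{-\psi(S^kz)}$, where
\[
 \psi=\begin{cases}I(\alpha|\zeta)-\log(1-\delta)&\text{on }C,\\
 I(\alpha)-\log\delta&\text{on }A\setminus C.\end{cases}
\]
The first $l$ predictions cost $o(n)$, since $I(\alpha)$ is integrable. Lemma \ref{calc}(a) and Birkhoff's
theorem give
\[
 I(\alpha_{[a_n,b_n)}|\eta_n)\lesssim(b_n-a_n)\int\psi\,\mathrm d\hm_A .
\]
The integral is at most
\[
 \kappa h_j+\delta-\log(1-\delta)-\delta\log\delta+\int_{A\setminus C}I(\alpha)\,\mathrm d\hm_A,
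\]
which tends to $\kappa h_j$ as $\delta\to0$.
\end{proof}

\begin{lemma}\label{increment}
If $\lambda_j<\infty$, then $h_j-h_{j-1}\leq m_j\max\{\lambda_j^+,0\}$.
\end{lemma}
\begin{proof}
The index $j-1$ is admissible. Fix $c>\max\{\lambda_j^+,0\}$, and let $\xi_n$ partition $A$ according to the
position of the $E_j$-component of $x(z)$ in a grid of mesh $e^{-c\kappa n}$. It has $O(e^{m_jc\kappa n})$ atoms.

Let $0\leq k<n$ and $z'\in(\cW_j\vee\xi_n\vee\alpha_{[0,k)})(z)$, and suppose that $v_k$ is not $(j-1)$-fast. By (S),
neither is $v_0$. But $v_0$ is $j$-fast, so its norm is that of its $E_j$-component. Therefore
\[
 |v_k|\leq e^{\lambda_j^+\tau_k}|v_0|=O\big(e^{\max\{\lambda_j^+,0\}\tau_n-c\kappa n}\big)\to0 .
\]
So Lemma \ref{coding} applies with the index $j-1$ and $\eta_n=\cW_j\vee\xi_n$. With \eqref{birk} and
Lemma \ref{calc}(c), it gives
\[
 n\kappa h_j\lesssim I(\xi_n|\cW_j)+I(\alpha_{[0,n)}|\cW_j\vee\xi_n)\lesssim n\kappa\,(m_jc+h_{j-1}).\qedhere
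\]
\end{proof}

If $\lambda_1<\infty$, Lemmas \ref{ends} and \ref{increment} bound $h(T,\beta|\cE)$ independently of $\beta$. Thus
$h<\infty$ in all cases of Theorem \ref{criterion}. From now on, $O(\ep)$ denotes a quantity bounded by $\ep$ times a
constant which depends only on the spectrum, on $h$ and on the parameter $s$.

\subsection{Orbit segments starting in a small cube}
Let $u$ be the number of indices with $\lambda_j>0$. For $s\geq0$ put
\begin{equation}\label{Theta}
 \Theta(s)=h_0s+\sum_{j=1}^u(h_j-h_{j-1})\max\{s-1/\lambda_j,0\}.
\end{equation}

\begin{proposition}\label{segment}
Let $0\leq s<1/\ep$ and $N=\lfloor sn/\kappa\rfloor$. Then
\begin{align*}
 n\big(\Theta(s)-O(\ep)\big)&\lesssim I(\alpha_{[0,N)}|\cE\vee\cD_n\vee\alpha_{(-\infty,0)})\\
 &\lesssim I(\alpha_{[0,N)}|\cE\vee\cD_n)\lesssim n\big(\Theta(s)+O(\ep)\big).
\end{align*}
\end{proposition}
\begin{proof}
The middle inequality is Lemma \ref{calc}(b). Given numbers $0=t_0\leq t_1\leq\dots\leq t_u<t_{u+1}=\infty$, divide
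$[0,N)$ into the blocks
\[
 J_j=\{k\in[0,N):\ t_j\leq\kappa k/n<t_{j+1}\},\qquad0\leq j\leq u.
\]
If $t_j=1/\lambda_j+O(\ep)$ for $1\leq j\leq u$, then summation by parts and $h_j\leq h$ give
\[
 \sum_{j=0}^u\kappa h_j\,\#J_j=n\big(\Theta(s)+O(\ep)\big)+o(n).
\]
By the chain rule, it suffices to estimate the information of each block given the earlier ones. Write $J_j=[a,b)$.

\emph{Upper bound.} Take $t_j=1/(\lambda_j+2\ep)$. If $\lambda_1=\infty$, then $J_0$ is empty, so only admissible
indices occur. Let $k\in J_j$ and $z'\in(\cE\vee\cD_n\vee\alpha_{[0,k)})(z)$. If $v_k$ is not $j$-fast, then $j<p$, and
(S) gives
\[
 |v_k|=O\big(e^{\lambda_{j+1}^+\tau_k-n}\big).
\]
This tends to zero uniformly in $k\in J_j$, because $\lambda_{j+1}^+t_{j+1}<1$ for $j<u$, and
$\lambda_{u+1}^+s\leq\ep s<1$. By Lemma \ref{coding},
\[
 I(\alpha_{J_j}|\cE\vee\cD_n\vee\alpha_{[0,a)})\lesssim\kappa h_j\,\#J_j .
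\]

\emph{Lower bound.} Take $t_j=1/(\lambda_j^--\ep)$. We show that
\[
 \kappa h_j\,\#J_j\lesssim I(\alpha_{J_j}|\cE\vee\cD_n\vee\alpha_{(-\infty,a)}).
\]
This is trivial if $J_j$ is empty, and also if $j=0$ and $\lambda_1=\infty$, since then $h_0=0$. Otherwise let
$\eta=S^{-a}\cW_j$, which refines $\cE\vee\alpha_{(-\infty,a)}$, and let $z'\in\eta(z)$. If $j=0$, then $v_0=0$. If
$j\geq1$, then (F) gives $|v_0|=O(e^{-\lambda_j^-\tau_a})=O(e^{-n})$, because $\lambda_j^-t_j>1$. Thus $\eta(z)$ meets a
bounded number of atoms of $\cD_n$, and $I(\cD_n|\eta)=o(n)$ by Lemma \ref{calc}(c). Using \eqref{birk} and
Lemma \ref{calc}(b), we conclude that
\begin{align*}
 \kappa h_j\,\#J_j\lesssim I(\alpha_{J_j}|\eta)&\leq I(\cD_n|\eta)+I(\alpha_{J_j}|\eta\vee\cD_n)\\
 &\lesssim I(\alpha_{J_j}|\cE\vee\cD_n\vee\alpha_{(-\infty,a)}).\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{criterion}}\label{S5}
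We first prove the three assertions up to errors $O(\ep)$, and then let $\ep$ tend to zero. Choose $\beta$ in
Proposition \ref{model} with $h(T,\beta|\cE)\geq h-\ep$. By Lemma \ref{ends}, we have $h-\ep\leq h_p\leq h$ in both
directions of time.

\subsection{The entropy formula}
For $0<\lambda_j<\infty$, put $\gamma_j^\ep=(h_j-h_{j-1})/\lambda_j$. Put $r_+^\ep=h_0$ if $\lambda_1<\infty$, and
$r_+^\ep=h_1$ if $\lambda_1=\infty$. Define $\gamma_j^\ep$ for $-\infty<\lambda_j<0$, and $r_-^\ep$, in the same way from
the reversed system.

By Lemma \ref{increment}, we have $0\leq\gamma_j^\ep\leq m_j+O(\ep)$, and the increments $h_j-h_{j-1}$ with
$\lambda_j\leq0$ are $O(\ep)$. Summing the increments in both directions of time gives
\begin{equation}\label{ent}
 h=r_\pm^\ep+\sum_{\pm\lambda_j>0}|\lambda_j|\gamma_j^\ep+O(\ep).
\end{equation}
By Lemma \ref{ends}, $r_\pm^\ep$ vanishes in the cases stated in Theorem \ref{main}(ii). The functions \eqref{Theta} for the
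two directions of time are
\begin{equation}\label{Thetapm}
 \Theta_\pm(s)=r_\pm^\ep s+\sum_{\pm\lambda_j>0}\gamma_j^\ep\max\{|\lambda_j|s-1,0\}.
\end{equation}

\subsection{The pointwise dimension}
Fix $L\geq1$, depending only on the spectrum, with $L|\lambda_j|\geq2$ for all non-zero exponents. We may assume $\ep L<1$.
Put
\[
 N=\lfloor Ln/\kappa\rfloor,\qquad\cP=\alpha_{[-N,0)},\qquad\cF=\alpha_{[0,N)} .
\]
Expanding $I(\cD_n\vee\cP\vee\cF|\cE)$ in two ways, we get
\begin{equation}\label{chain}
 I(\cD_n|\cE)=I(\cP\vee\cF|\cE)-I(\cP\vee\cF|\cE\vee\cD_n)+I(\cD_n|\cE\vee\cP\vee\cF).
\end{equation}
We estimate the three terms on the right in turn.

By \eqref{birk}, Lemma \ref{calc}(b) and Lemma \ref{coding} with $j=p$,
\[
 nLh_p\lesssim I(\cF|\cW_p)\lesssim I(\cF|\cE\vee\cP)\lesssim I(\cF|\cE)\lesssim nLh_p .
\]
By time reversal, $I(\cP|\cE)=nLh_p+o(n)$ as well. So the first term is $n(2Lh+O(\ep))+o(n)$.

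The second term is $I(\cP|\cE\vee\cD_n)+I(\cF|\cE\vee\cD_n\vee\cP)$. By Lemma \ref{calc}(b), the last summand lies, up to
$o(n)$, between the two informations in Proposition \ref{segment}. Apply that proposition in both directions of time. By
\eqref{ent} and \eqref{Thetapm}, the second term is, up to $o(n)$,
\[
 n\big(\Theta_+(L)+\Theta_-(L)+O(\ep)\big)=n\Big(2Lh-\sum_j\gamma_j^\ep+O(\ep)\Big).
\]

For the third term, let $z'\in(\cE\vee\cP\vee\cF)(z)$, and let $j$ be the index of a largest component of $v_0$. If
$\lambda_j>0$, then (F) gives $|v_0|=O(e^{-\lambda_j^-\tau_N})=O(e^{-n})$, since $L\lambda_j^->1$. If $\lambda_j<0$, the same
holds by time reversal. Otherwise $|v_0|$ is the norm of the component with exponent zero. So, once this component of $x(z)$ is
located in a grid of mesh $e^{-n}$, only boundedly many atoms of $\cD_n$ remain. By Lemma \ref{calc}(c), the third term lies
between $0$ and $m^0n+o(n)$.

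Substitute these estimates in \eqref{chain}. On $A$, the informations $I(\cD_n|\cE)$ computed with $\hm_A$ and with $\hm$ differ
by a term independent of $n$. Hence Lemma \ref{cubes} gives
\begin{equation}\label{dim}
 \sum_j\gamma_j^\ep-O(\ep)\leq\underline{\dim}\,\mu\leq\overline{\dim}\,\mu\leq\sum_j\gamma_j^\ep+m^0+O(\ep).
\end{equation}

\subsection{The local entropy}
Assume $m^0=0$, and fix $s$ with $\pm s\geq0$ and $\ep|s|<1$. The number of visits to $A$ between the times $0$ and $sn$ is
$|s|n/\kappa+o(n)$. So, for $z\in A$, the atom $\widetilde\alpha^s_n(z)$ lies between atoms of partitions $\alpha_J$ whose lengths
are as close to $|s|n/\kappa$ as we wish, relative to $n$. Adding or removing the single symbol at time $0$ costs $o(n)$. By
Lemma \ref{cubes}, Proposition \ref{segment} and \eqref{dim}, both $\underline h_{\widetilde\alpha}(s)$ and
$\overline h_{\widetilde\alpha}(s)$ therefore equal
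\begin{equation}\label{loc}
 \sum_j\gamma_j^\ep+\Theta_\pm(|s|)+O(\ep)=r_\pm^\ep|s|+\sum_j\gamma_j^\ep\max\{1,\lambda_js\}+O(\ep).
\end{equation}
Let $\xi$ be any partition of $X$ with finite entropy. By Lemma \ref{calc}(b) and the conditional Shannon--McMillan--Breiman
theorem,
\begin{align*}
 I(\xi^s_n|\cE\vee\cD_n\vee\widetilde\alpha^s_n)&\lesssim I(\xi^s_n|\cE\vee\widetilde\alpha^s_n)\\
 &\lesssim|s|n\big(h(T,\xi\vee\widetilde\alpha|\cE)-h_p\big)\leq|s|n\ep .
\end{align*}
Thus $\overline h_\xi(s)\leq\overline h_{\widetilde\alpha}(s)+|s|\ep$. It follows that $\underline h(s)$ and $\overline h(s)$ are
also given by \eqref{loc}.

Finally, the numbers $\gamma_j^\ep$ and $r_\pm^\ep$ are bounded. Choose a sequence $\ep\to0$ along which they converge, and pass to
the limit in \eqref{dim}, \eqref{ent} and \eqref{loc}. This gives (i), (ii) and (iii), and completes the proof of
Theorem \ref{criterion}. \qed

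\section{Semialgebraic and piecewise smooth systems}\label{S6}
In this section we verify the hypotheses of Theorem \ref{criterion} for our two classes of systems.

\subsection{Existence of the Lyapunov spectrum}
We use the semi-invertible multiplicative ergodic theorem \cite[Theorem 4.1]{FLQ}. It states that a cocycle of matrices, not
necessarily invertible, with integrable $\log^+$ norm over an invertible ergodic base has a measurable equivariant splitting, on
each summand of which all non-zero vectors have the same exponent in $[-\infty,\infty)$.

\begin{lemma}\label{exists}
Under \eqref{finite}, there is a Lyapunov spectrum with $\lambda_1<\infty$.
\end{lemma}
\begin{proof}
For large $\Lambda$, the set $\Gamma=\{z:|D^n(z)|\leq e^{\Lambda n}\text{ for all }n\geq1\}$ has positive measure. By Kac's formula,
the cocycle induced on $\Gamma$ has integrable $\log^+$ norm, so the theorem just quoted applies to it. Its restriction to a summand
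has a single exponent. By Oseledets' theorem all singular values of the restriction grow at that rate, so the convergence is uniform
on unit vectors. It remains to divide the exponents by the mean return time.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We use the notion of complexity and the facts (C1)--(C3) of Appendix \ref{app}.

\emph{Complexity of the iterates.} Like every semialgebraic set, the graph of $f$ is the projection of a real algebraic set
$\{Q(c,x,x',w)=0\}$. Put $c_k=\mathbf c(\theta^k\omega)$. The graph of $\varphi^n_\omega$ is then the projection to the variables
$(x_0,x_n)$ of
\[
 \Big\{\sum_{k=0}^{n-1}Q(c_k,x_k,x_{k+1},w_k)^2=0\Big\}.
\]
This is one equation of bounded degree in $O(n)$ variables. By (C3), the graph has complexity at most $C_0^n$, with $C_0$ independent
of $\omega$.

\emph{Finiteness of the entropy.} Let $\beta$ be a finite semialgebraic partition of $M$. By (C1) and (C2), the partition
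$\bigvee_{k<n}(\varphi_\omega^k)^{-1}\beta$ has at most $(C_\beta\,n\,C_0^n)^c$ atoms, where $c$ does not depend on $\beta$. An
increasing sequence of such partitions generates the Borel sets of $M$. Hence $h\leq c\log C_0<\infty$.

\emph{Condition} (A0) holds because $\varphi_\omega$ is $C^1$ near almost every point.

\emph{Condition} (A1). Cover $M$ by countably many smooth semialgebraic charts with bounded images, for instance by restrictions of
orthogonal projections. Let $Y$ be the set of $(\omega,x)$ such that $x$ lies in a given compact subset of a chart and the maps are
$C^1$ near every point of the forward orbit. Countably many such sets cover $\Omega\times M$ mod $0$.

Fix $K$, $n$ and $\omega$. Let $g$ be the expression of $\varphi_\omega^n$ in the chart, and let $Z\subset\R^{2d}$ be its graph over the
open set of points near which $g$ is defined and $C^1$. Then $Z$ is a bounded $C^1$ manifold of complexity $e^{O(n)}$, by (C1). For
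$(\omega,x)\in Y\cap\varPhi^{-n}Y$, it contains $(x,g(x))$, and its tangent plane there is the graph of $D^n(\omega,x)$.

Identify a $d$-plane with its orthogonal projection. A grid in the space of matrices divides the Grassmannian into $O(\rho^{-4d^2})$ sets
of diameter at most $\rho$ and of bounded complexity. Divide $Z$ according to the set containing its tangent plane, and apply
Lemma \ref{kurdyka} to each part. This covers $Z$ by $\rho^{-4d^2}e^{O(n)}$ pieces.

Two points $y,y'$ of one piece are joined inside it by a path of length at most $c|y-y'|$, where $c=c(d)$. The velocity of this path is
tangent to $Z$, so its distance to $T_yZ$ is at most $\rho$ times its norm. Integrating along the path gives
\[
 \operatorname{dist}(y-y',T_yZ)\leq c\rho\,|y-y'| .
\]
With $\rho=e^{-Kn}/c$, this is \eqref{flat}, and the number of pieces is at most $e^{Cn}$.

It remains to choose the pieces measurably in $\omega$. For fixed $K$ and $n$, their number and complexity are bounded, so they belong to
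a single semialgebraic family. The statement that they cover $Z$ and satisfy \eqref{flat} is a first-order condition on
$(c_0,\dots,c_{n-1})$ and on the parameters of that family. By semialgebraic choice \cite[Chapter 6]{vdD}, these parameters can be taken
to be semialgebraic, hence Borel, functions of $(c_0,\dots,c_{n-1})$. Making the pieces disjoint gives (A1).

Theorem \ref{main} now follows from Theorem \ref{criterion}. \qed

\subsection{Proof of Theorem \ref{smooth}}
Condition \eqref{finite} follows from Birkhoff's theorem, so Lemma \ref{exists} provides a spectrum with $\lambda_1<\infty$. Condition (A0)
holds for the sets obtained by fixing an atom of $\mathcal A$, a bound $\ell\leq k$, and a ball of radius $e^{-k}/2$ in $M$.

To verify (A1), let $Y$ be the set of $(\omega,x)$ such that $x$ lies in a given compact subset of a chart and
\[
 \sum_{k=0}^{n-1}\big(\ell+I(\mathcal A)\big)\circ\varPhi^k(\omega,x)\leq\Lambda n\qquad\text{for all }n\geq1 .
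\]
By Birkhoff's theorem, countably many such sets cover $\Omega\times M$ mod $0$. The $\mathcal A$-name $(a_0,\dots,a_{n-1})$ of a point of $Y$
satisfies $\prod_k\mu(a_k)\geq e^{-\Lambda n}$. So there are at most $e^{\Lambda n}$ names.

Fix $(\omega,x)\in Y\cap\varPhi^{-n}Y$, with name $(a_k)$, and put $\ell_k=\ell(\varPhi^k(\omega,x))$. Let $g_0=\mathrm{id}$ and
$g_{k+1}=\varphi_{\theta^k\omega,a_k}\circ g_k$. We check by induction that $g_k$ is defined on $B=B(x,e^{-\Lambda n})$, with
$|\mathrm dg_k|\leq e^{\ell_0+\dots+\ell_{k-1}}$. Indeed, for $k<n$ this bound implies $g_k(B)\subset B(\varphi^k_\omega x,e^{-\ell_k})$, where (H)
applies. The chain rule for the covariant Hessian contains no curvature term, and gives
\[
 |\nabla\mathrm dg_{k+1}|\leq e^{\ell_k}\big(|\mathrm dg_k|^2+|\nabla\mathrm dg_k|\big).
\]
Hence $|\nabla\mathrm dg_n|\leq ne^{2\Lambda n}$ on $B$.

For a small constant $c$, both $B(x,ce^{-\Lambda n})$ and its image under $g_n$ lie in a fixed compact subset of the chart. There the metric and
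its Christoffel symbols are bounded. So the second derivatives of $g_n$ in the chart are $O(e^{3\Lambda n})$ on this ball.

Partition $Y\cap\varPhi^{-n}Y$ according to the name and to the position of $x$ in a grid of mesh $c'e^{-(K+3\Lambda)n}$, with $c'$ small. If
$(\omega,x')$ lies in the same piece as $(\omega,x)$, then $\varphi^n_\omega x'=g_n(x')$, and Taylor's formula gives
$|v'-D^n(\omega,x)v|\leq e^{-Kn}|v|$. There are $e^{O(n)}$ pieces. This proves (A1), and Theorem \ref{criterion} completes the proof. \qed

\appendix
\section{Geometric decomposition}\label{app}
A finite family of subsets of $\R^k$ has \emph{complexity at most} $\Delta\geq2$ if its members are Boolean combinations of sign conditions on a common
list of at most $\Delta$ polynomials of degree at most $\Delta$. We write $\operatorname{poly}(\Delta)$ for a bound $\Delta^c$, where $c$ depends only on
the dimensions and formulas involved, and never on the coefficients. We use three standard facts; see \cite[Chapters 5, 11 and Theorem 14.16]{BPR}, and
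\cite[Section 9.1]{BCR} for smoothness.

\begin{itemize}
\item[(C1)] A set defined by a fixed first-order formula from sets of complexity $\Delta$ has complexity $\operatorname{poly}(\Delta)$.
\item[(C2)] A family of complexity $\Delta$ has an adapted cylindrical decomposition into $\operatorname{poly}(\Delta)$ cells of complexity
$\operatorname{poly}(\Delta)$. Each cell is the graph of a smooth function over a cell of $\R^{k-1}$, or a band between such graphs.
\item[(C3)] The projection to $\R^k$ of the zero set of one polynomial of degree $q$ in $k+n$ variables has complexity at most $C(k,q)^{n+1}$.
\end{itemize}

Call a set $c$-\emph{quasiconvex} if any two of its points $y,y'$ are joined inside it by a piecewise $C^1$ path of length at most $c|y-y'|$. The following
lemma is Kurdyka's theorem \cite{Ku} with a bound on the number of pieces. We go through his argument in order to obtain the bound.

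\begin{lemma}\label{kurdyka}
A bounded set $Z\subset\R^k$ of complexity $\Delta$ is the union of $\operatorname{poly}(\Delta)$ sets of complexity $\operatorname{poly}(\Delta)$ which are
$c(k)$-quasiconvex.
\end{lemma}
\begin{proof}
We argue by induction on $k$. For $k=1$, the set is a union of points and intervals. The construction below uses (C1) and (C2) a number of times in succession
which is bounded in terms of $k$. So all counts and complexities remain $\operatorname{poly}(\Delta)$.

\emph{Step 1: graphs and bands of bounded slope.} Let $B\subset\R^{k-1}$ be a bounded smooth cell, and let $g_1<g_2$ be smooth semialgebraic functions on $B$ whose
derivatives along $B$ are bounded in terms of $k$. Cut $B$ into quasiconvex pieces by induction. Over each piece, the graph of $g_1$ is quasiconvex, since paths can
be lifted. So is the band between $g_1$ and $g_2$: lift a path to the graph of $(1-t)g_1+tg_2$ through the first point, and then move vertically to the second
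point.

\emph{Step 2: sets of dimension less than $k$.} By (C2), we may assume that $Z$ is a smooth cell. At each point, some coordinate axis makes an angle at least
$\arcsin k^{-1/2}$ with the tangent space of $Z$. Divide $Z$ into $k$ sets accordingly. Decompose each of them by (C2), with the corresponding axis as the last
coordinate. The resulting cells are submanifolds of $Z$, so their tangent spaces satisfy the same angle bound. They are thus graphs of bounded slope, and Step 1
applies.

\emph{Step 3: the general case.} Choose $\delta=\delta(k)>0$ with the following property: for any $2k$ unit vectors $\nu_i$, there is a unit vector $w$ with
$|\langle w,\nu_i\rangle|\geq2\delta$ for all $i$. This is possible because thin bands around $2k$ equators cannot cover the sphere. Fix a finite semialgebraic
partition of the unit sphere into sets of diameter at most $\delta$.

Take a cylindrical decomposition adapted to $Z$. For each graph lying over an open cell of $\R^{k-1}$, divide that cell according to the set containing the upward
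unit normal of the graph. Replace the decomposition of $\R^{k-1}$ by one adapted to the old cells and to all these subsets. Repeat the procedure in
$\R^{k-1},\dots,\R^2$.

Cells of dimension less than $k$ are covered by Step 2. An open cell $U\subset Z$ is given by inequalities
\[
 g_i^-(y_1,\dots,y_{i-1})<y_i<g_i^+(y_1,\dots,y_{i-1}),\qquad1\leq i\leq k,
\]
where $g_i^\pm$ is defined on the projection of $U$ to $\R^{i-1}$. At a point of $\partial U$, the first inequality that fails becomes an equality. So $\partial U$
lies in the union of the $2k$ smooth hypersurfaces $H_i^\pm=\{y_i=g_i^\pm\}$. By construction, the unit normal of each varies by at most $\delta$. Hence there is a
unit vector $w$ whose scalar product with all these normals is at least $\delta$ in absolute value.

Rotate the coordinates so that $w$ is the last axis, and take a cylindrical decomposition adapted to $U$ and the $H_i^\pm$. The part of $U$ over the non-open cells
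of $\R^{k-1}$ is covered by Step 2. Over an open cell, $U$ is a union of maximal bands. Each graph bounding such a band is a cell contained in $\partial U$, hence in
one of the $H_i^\pm$. Its slope is therefore at most $1/\delta$. Step 1 now completes the proof.
\end{proof}

\end{document}
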